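\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\p}{\partial}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\title{Global Solutions with Double Exponential Vorticity Gradient Growth on the Surface of a Capillary Bubble in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a two-dimensional ideal fluid surrounding a bubble with surface tension. There is no rigid boundary and no external force. We construct classical solutions of finite energy, starting arbitrarily close to a circular bubble at rest, which exist for all positive times and whose vorticity gradient grows double exponentially on the free surface itself.
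\end{abstract}

\section{Introduction}
Let an incompressible fluid fill the exterior $\calD_t\subset\R^2$ of a closed curve $\Gamma_t$, which encloses a bubble of area $\pi$. The velocity $u$, which decays at infinity, and the pressure $p$ solve
\begin{equation}\label{euler}
\p_tu+u\cdot\nabla u+\nabla p=0,\qquad\nabla\cdot u=0\qquad\text{in }\calD_t.
\end{equation}
Let $\mathcal N$ be the unit normal pointing out of the fluid, and let $V_\Gamma$ and $\mathcal H$ be the corresponding normal speed and curvature of $\Gamma_t$. The boundary conditions are
\begin{equation}\label{bc}
V_\Gamma=u\cdot\mathcal N,\qquad p=\sigma\mathcal H\qquad\text{on }\Gamma_t.
\end{equation}
The pressure at infinity is an unknown function of time. After rescaling time we may take $\sigma=1$.

Local well-posedness for the free boundary Euler equations with surface tension is classical \cite{ABZ,CS,SZ}. The global theory mostly concerns irrotational flows under an asymptotically flat surface, where waves disperse; see \cite{IP}. In the presence of vorticity, long time regularity for 3D gravity waves is proved in \cite{GP}, and global regularity for 2D gravity waves with two point vortices retreating from the surface is proved in \cite{SSW}.

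One obstacle to a global theory is the creation of small scales in the vorticity $\omega=\p_1u_2-\p_2u_1$. Kiselev and \v Sver\'ak \cite{KS} showed that in a rigid disk $\nabla\omega$ can grow double exponentially, which is the fastest possible type of growth there; see \cite{Zl2} for the half-plane. Without a wall much less is known. Zlato\v s \cite{Zl} obtained exponential growth of $\nabla^2\omega$ on the torus. Chen and Zhang \cite{CZ} recently obtained double exponential growth in the plane, for a solution with infinite energy and unbounded velocity.

For free boundaries, Hu, Luo and Yao \cite{HLY} proved double exponential growth at the rigid bottom of a periodic fluid layer, and Tu \cite{Tu} treated an unbounded layer. Hu \cite{Hu} considered a capillary drop, which has no rigid boundary. He pointed out that the mechanism of \cite{KS} does not readily carry over to a moving surface, and proved instead exponential growth of $\nabla^2\omega$ in the bulk. These three results hold during the lifespan of the solution, which is not known to be infinite. See also \cite{LY} for vorticity gradient blow-up connected with the collapse of a cavity.

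This leaves two questions. Can a free surface sustain double exponential growth without any wall? And can such growth really continue for infinite time in a free boundary flow? We answer both affirmatively. We call a solution \emph{classical} if $\Gamma_t$ is $C^2$, if $u$, $\nabla u$ and $p$ are continuous up to $\Gamma_t$, and if \eqref{euler}--\eqref{bc} hold pointwise.

\begin{thm}\label{main}
There are universal constants $U_0,c_*>0$ such that for every $U\in(0,U_0)$ and $R\ge1$ there are $\eps_0,\ell_0,C_*>0$ with the following property. Let $\omega_0\in C_c^\infty(\R^2)$ be odd in $x_2$, nonnegative for $x_2>0$, and supported in $\{|x|\le R,\ x_1\ge-1/2\}$. Assume $0<\eps:=\|\omega_0\|_{L^\infty}\le\eps_0$.
\begin{enumerate}
\item[(a)] There is a classical finite energy solution of \eqref{euler}--\eqref{bc} with $\sigma=1$, defined for all $t\ge0$, such that $0\in\Gamma_0$ and $\omega(0)=\omega_0|_{\calD_0}$. Its boundary has a parametrization $z(t,\alpha)$ with
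\[
\|z_\alpha-z_{*\alpha}\|_{H^{7/4}}\le C_*\eps,\qquad
\|z_\alpha-z_{*\alpha}\|_{L^\infty}+\|z_t+(U,0)\|_{L^\infty}\le C_*\eps(1+t)^{-1/10}.
\]
Here $z_*$ is a steady bubble moving with velocity $(-U,0)$ through an irrotational fluid, and it differs from the unit circle by $O(U^2)$ in $H^4$.
\item[(b)] If moreover $\omega_0=\eps$ on $\{|x|\le1/4,\ x_2\ge\ell_0\}$, then for all $t\ge0$
\begin{equation}\label{growth}
\eps\exp\big(e^{c_*\eps t}\big)\le\|\nabla\omega(t)\|_{L^\infty(\Gamma_t)}
\le\|\nabla\omega(t)\|_{L^\infty(\calD_t)}\le\exp\big(C'e^{C_*\eps t}\big),
\end{equation}
where $C'$ depends on the data.
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{enumerate}
\item Take $\omega_0=\eps f$ with a fixed profile $f$, and let $U$ and then $\eps$ be small. Then $u(0)$ is arbitrarily small in $L^2\cap C^1$, and $\Gamma_0$ is arbitrarily close to a circle in $C^2$.
\item The initial vorticity is prescribed, whereas $\Gamma_0$ and the irrotational part of $u(0)$ are produced by the proof. Thus (a) is a result of stable manifold type. It does not assert global existence for all small data.
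\item The solution satisfies $\omega(t)\in C^1(\overline{\calD_t})$, $u(t)\in H^s$ and $\Gamma_t\in H^{s+1}$ for some $s>2$. This is the level of regularity used for irrotational waves in \cite{ABZ}. We do not prove that $\Gamma_0$ is $C^\infty$, and we do not address uniqueness.
\item The proof uses that the fluid lies outside $\Gamma_t$. It does not apply to the bounded drop of \cite{Hu}.
\end{enumerate}
\end{rmk}

To our knowledge, these are the first global free boundary Euler flows shown to have double exponential growth. In \cite{HLY,Hu,Tu} the growth takes place far from the free surface, so conservation of energy gives enough control of the surface. Here we must control it in $C^2$ for all time, while $\nabla\omega$ becomes double exponentially large on it.

\subsection{Strategy of the Proof}
Seen from the moving bubble, the fluid has a hyperbolic stagnation point at the rear of $\Gamma_t$. Rear stagnation points of traveling dipoles were used to create small scales in \cite{CJ,JYZ,CZ}. In Section \ref{sec:conf} we show that all the vorticity, except for a set of exponentially small area, is swept downstream. What remains is enough for the argument of \cite{KS}, but its force on the surface is integrable in time. That receding vorticity has a decaying effect on the surface is also the idea behind \cite{SSW}.

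Free capillary waves on a closed curve do not decay. We therefore prescribe the vorticity at $t=0$ and require the waves to vanish at $t=\infty$. Solving backward from infinity is familiar from the construction of multi-solitons \cite{Ma,MRT}. Since our data sit at both ends of the time interval, we use a Galerkin approximation, set up in Section \ref{sec:form}, and a degree argument.

The main difficulty is that the estimates for the surface may use no derivative of $\omega$, and not even $\|\nabla u\|_{L^\infty}$. We measure regularity in time rather than in space. In Section \ref{sec:press} we show that the pressure generated by bounded vorticity has almost two time derivatives, apart from explicit terms linear in the surface motion. This is related to the doubling of pressure regularity in \cite{Is}. In Section \ref{sec:energy} these explicit terms are shown to cancel in the energy identity, or to modify the energy. For capillary waves one time derivative is worth $3/2$ space derivatives, so $7/5$ time derivatives of the energy suffice to close the estimates. Theorem \ref{main} is proved in Section \ref{sec:main}.

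We identify $\R^2$ with $\mathbb C$ and set $E=\{|w|>1\}$, $A=\{1<|w|<2\}$ and $\tau=1+t$. The symbol $\int$ without limits denotes the area integral over $E$, unless a time variable is indicated. On the circle $w=e^{i\alpha}$, $\oint$ is the integral in $\alpha$, $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing, and $\|\cdot\|_\rho$ is the $H^\rho$ norm. We write $\Delta_sf=f(t+s)-f(t)$, always with $0<s\le1$. The letter $C$ denotes universal constants. Constants implied by $\lesssim$ and $O(\cdot)$ may depend on $U$, $R$ and fixed exponents, but on nothing else.

\section{Symmetry and Conformal Coordinates}\label{sec:form}
All flows below are symmetric about the $x_1$ axis. As in \cite{DKSZ}, we describe $\calD_t$ by a conformal map $z(t,\cdot):E\to\calD_t$,
\begin{equation}\label{z}
z=c+rw+\sum_{j\ge1}a_jw^{-j},\qquad r^2=1+\sum_{j\ge1}ja_j^2,
\end{equation}
with real coefficients. The second relation fixes the area. Put $J=|z'|^2$, where $z'=\p_wz$, and $\kappa=\Im(z_{\alpha\alpha}/z_\alpha)/|z_\alpha|=-\mathcal H$. A displacement $\delta$ of the curve has normal flux $\Theta_\delta=\Im(\bar\delta z_\alpha)$. We write $\Theta=\Theta_{z_t}$, which has mean zero.

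For a real function $\vartheta$ on the circle, with mean-free part $\vartheta^\circ$, set
\[
G_\vartheta(w)=\frac1\pi\oint\frac{\vartheta^\circ(\alpha)}{w-e^{i\alpha}},\qquad F_\vartheta=G_\vartheta/z'.
\]
These functions are holomorphic in $E$ and decay like $w^{-2}$. On the circle $iwG_\vartheta=2i\mathbb P_-\vartheta$, where $\mathbb P_-$ projects onto negative frequencies. Let $G=G_\Theta$, $F=F_\Theta$, and let $\phi$ satisfy $\Theta=-|\p_\alpha|\phi$. Then $iwG=\phi_\alpha+i\Theta$ on the circle.

We regard $\omega$ as a function of $w$, odd in $w_2$. Let $\varpi=J\omega$, and let $\psi$ be the decaying solution of $\Delta\psi=\varpi$ in $E$ which vanishes on the circle. Put $V=\nabla^\perp\psi=2i\p_{\bar w}\psi$, and let $g$ be the radial derivative of $\psi$ on the circle. The velocity and the vorticity equation are
\begin{equation}\label{transport}
u\circ z=\frac{\bar G+V}{\bar z'},\qquad\omega_t+b\cdot\nabla\omega=0,\qquad b=\frac{\bar G+V}{J}-\frac{z_t}{z'}.
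\end{equation}
The field $b$ is tangent to the circle and to the real axis. Its flow preserves the physical area $J\,dw$, and $\varpi_t+\nabla\cdot(b\varpi)=0$. In particular $\omega\ge0$ in the upper half of $E$ at all times.

\begin{lem}\label{lem:P}
Let $z$ and $\omega$ be smooth, with $\omega$ compactly supported, and assume \eqref{transport}. Then $u$ satisfies \eqref{euler} and the kinematic condition. Up to a function of time, the boundary pressure is given by
\begin{equation}\label{bern}
-p=\phi_t+Q+P,\qquad Q=\tfrac12|F|^2-\Re(z_tF),
\end{equation}
where $P$ is the mean-free function determined by
\begin{align}
\langle P,\vartheta\rangle&=\int\frac\varpi J\Im\big((\bar G+V)G_\vartheta\big)+\oint\frac gJ\Big(\Im(\bar GG_\vartheta)+\frac g2\vartheta^\circ\Big)\label{P1}\\
&=4\int\psi\Im(\bar F'F_\vartheta')+\Re\int\frac{V^2F_\vartheta'}{\bar z'}.\label{P2}
\end{align}
\end{lem}
\begin{proof}
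The field $\p_tu+u\cdot\nabla u$ is curl free, and by symmetry it has no circulation. So it equals $-\nabla p$ for some $p$. Since $u-z_t$ is tangent to $\Gamma_t$,
\[
\p_t(u\cdot z_\alpha)+\p_\alpha\big(p+\tfrac12|u|^2-u\cdot z_t\big)=0,\qquad u\cdot z_\alpha=\phi_\alpha+g.
\]
This gives \eqref{bern}, where modulo constants
\[
P=\p_\alpha^{-1}g_t+\frac gJ\Big(\phi_\alpha-\Re(\bar z_tz_\alpha)+\frac g2\Big).
\]
Let $\vartheta$ have mean zero. Green's identity gives $\int\varpi S=-\oint gS$ for decaying harmonic $S$. Apply it first to the imaginary part of the primitive of $G_\vartheta$, for which $S_\alpha=\vartheta$, and then to $\Im(z_tF_\vartheta)$. We obtain
\[
\langle\p_\alpha^{-1}g_t,\vartheta\rangle=\int\varpi\Im(bG_\vartheta)=\int\frac\varpi J\Im\big((\bar G+V)G_\vartheta\big)+\oint g\Im(z_tF_\vartheta).
\]
On the circle $J\Im(z_tF_\vartheta)+(\phi_\alpha-\Re(\bar z_tz_\alpha))\vartheta=\Im(\bar GG_\vartheta)$, so \eqref{P1} follows.

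With $K=\Im(\bar FF_\vartheta)$, the part of \eqref{P1} linear in $\varpi$ is $\int\varpi K+\oint gK=\int\psi\Delta K$. Let $v=V/\bar z'$, which is divergence free in $\calD_t$ and tangent to $\Gamma_t$. Since $v\cdot\nabla v=\frac12\nabla|v|^2+\omega v^\perp$, the quadratic part is
\[
-\int_{\calD_t}(v\cdot\nabla v)\cdot\bar F_\vartheta\,dx=\int_{\calD_t}v\otimes v:\nabla\bar F_\vartheta\,dx.
\]
Changing variables gives \eqref{P2}.
\end{proof}

\subsection{The Approximate Problem}
Let $Z_n$ be the real span of $w,1,w^{-1},\dots,w^{-n}$. Let $\mathcal C_n$ be the space of cosine polynomials of degree at most $n+1$, and let $\Pi$ be the projection onto $\mathcal C_n$. If $z\in Z_n$ is conformal, then $\delta\mapsto\Theta_\delta=J\Re(\delta/(wz'))$ is an injective, hence bijective, map from $Z_n$ to $\mathcal C_n$. Its inverse is given by the Polubarinova--Galin formula
\begin{equation}\label{PG}
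\delta=wz'\,\mathcal S(\Theta_\delta/J),\qquad\mathcal Sf=\tfrac1{2\pi}\textstyle\oint f+2\mathbb P_-f.
\end{equation}
Fix a smooth cutoff $\chi_0$ equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. For $T\ge1$ and $\mu\in[0,1]$ put $\chi(t)=\mu\chi_0(t/T)$. We couple \eqref{transport} to the following equations for $X=(z,\phi)\in Z_n\times\mathcal C_n$:
\begin{equation}\label{gal}
\Theta_{z_t}=-|\p_\alpha|\phi,\qquad\phi_t=\Pi(\kappa-Q-\chi P).
\end{equation}

When $\chi=0$, this system has a traveling solution $X_*$ with $z_t=-U$. Indeed, in that case $Q=2U^2r^2J^{-1}\sin^2\alpha-U^2/2$, and we need $\Pi(\kappa-Q)$ to be constant. Keep only odd $j$ in \eqref{z}, so that $\kappa-Q$ is $\pi$-periodic. The linearization of $\kappa$ at the unit circle is
\begin{equation}\label{L}
(a_j)\longmapsto\sum_jj(j+2)a_j\cos(j+1)\alpha.
\end{equation}
It is an isomorphism from $H^4$ onto the mean-free $\pi$-periodic elements of $\mathcal C_n$ with the $H^2$ norm, uniformly in $n$. For small $U$, the implicit function theorem gives a profile $z_*$ with $\|z_*-w\|_4+|\phi_{*t}-1|\le CU^2$. We impose
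\begin{equation}\label{data}
z(0,1)=0,\qquad\omega(0)=\omega_0\circ z(0),\qquad X_\alpha(t)=X_{*\alpha}\ \text{ for }t\ge T,
\end{equation}
where $z(0,1)$ is the value at $t=0$, $w=1$.

We will use a Hamiltonian form of \eqref{gal}. For $X_j=(z_j,\phi_j)\in\mathbb C\times\R$ write
\[
\det(X_1,X_2,X_3)=\phi_1\Im(\bar z_2z_3)+\phi_2\Im(\bar z_3z_1)+\phi_3\Im(\bar z_1z_2),
\]
and let $W(X)=\oint|z_\alpha|+\frac12\langle|\p_\alpha|\phi,\phi\rangle$. For $\delta\in Z_n$, splitting into normal and tangential components gives $Q\Theta_\delta+\phi_\alpha\Im(\bar\delta z_t)=-\frac12\Im(F^2\delta z_\alpha)$. The right side has integral zero by Cauchy's theorem. Also, $\oint\kappa\Theta_\delta$ is the variation of length. Therefore \eqref{gal} implies
\begin{equation}\label{weak}
\oint\det(X_\alpha,X_t,Y)=W'(X)Y-\chi\langle P,\Theta_\delta\rangle
\end{equation}
for every $Y\in Z_n\times\mathcal C_n$ with first component $\delta$. The left side is the Marsden--Weinstein form \cite{MW} for the space curve $X$.

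\subsection{The A Priori Estimate}
Define
\[
[f]_\rho=\sup_{t\ge0,\ 0<s\le1}\tau^{11/10}s^{-2/5}\|\Delta_sf\|_\rho,\qquad|f|_\rho=[f]_\rho+\sup_{t\ge0}\tau^{11/10}\|f\|_\rho,
\]
and
\begin{align*}
D_0&=|z_{\alpha t}|_0+|\phi_{\alpha t}|_{-1/2},\\
D&=D_0+|z_{tt}|_{-1/2}+|\phi_{tt}|_{-1}+[z_\alpha]_{3/2}+[\phi_\alpha]_1+\sup_t\|z_\alpha-z_{*\alpha}\|_{7/4}.
\end{align*}

\begin{prop}\label{key}
Let $U<U_0$ and $R\ge1$. There are $D_*\in(0,U^3]$ and $\eps_0>0$, independent of $n,T,\mu$, such that every smooth solution of \eqref{transport}, \eqref{gal}, \eqref{data} with $\eps\le\eps_0$ and $D\le D_*$ satisfies $D\lesssim\eps$.
\end{prop}

The hypotheses of this proposition are in force until the end of Section \ref{sec:energy}. We write $d=D\tau^{-11/10}$.

We first record what $D$ controls. Fix $m\in C_c^\infty(0,1)$ with integral one and with vanishing first and second moments. Let $k(s)=2m(2s)-m(s)$, whose moments of order $0,1,2$ vanish. Then
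\begin{equation}\label{LP}
f(t)=\int m(s)f(t+s)\,ds+\sum_{h=1,\frac12,\frac14,\dots}f_h(t),\qquad f_h(t):=\int k(s)f(t+hs)\,ds.
\end{equation}
We have
\begin{equation}\label{blocks}
\begin{aligned}
\|z_h\|_\rho&\le Cd\,h^{\frac75+\frac23(1-\rho)},&&-\tfrac12\le\rho\le\tfrac52,\\
\|\phi_h\|_\rho&\le Cd\,h^{\frac75+\frac23(\frac12-\rho)},&&-1\le\rho\le2.
\end{aligned}
\end{equation}
At the endpoints this is Taylor's formula, and the other cases follow by interpolation. The same bounds hold with $k$ replaced by one of its derivatives, so each time derivative costs a factor $h^{-1}$. Summing in \eqref{LP} gives
\begin{equation}\label{incr}
\begin{gathered}
\|z_{\alpha t}\|_{11/20}+\|\phi_{\alpha t}\|_{1/20}+\|z_{tt}\|_{1/20}\le Cd,\\
\|\Delta_sz_t\|_{1/2}+\|\Delta_s\phi_t\|_0\le Cd\,s^{11/15},\qquad
\|\Delta_sz_t\|_{1/4}+\|\Delta_s\phi_\alpha\|_{1/4}\le Cd\,s^{9/10}.
\end{gathered}
\end{equation}
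Integrating the means of $z_{tt}$ and $\phi_{tt}$ backward from $T$, we also get
\begin{equation}\label{zt}
\|z_t+U\|_{31/20}+\|\phi_t-\phi_{*t}\|_{21/20}\le CD.
\end{equation}
Hence $\|\Theta+U\cos\alpha\|_{31/20}\le CU^3$. As $H^{31/20}\subset C^{1,1/20}$, the field $b^0=b-V/J$ satisfies
\begin{equation}\label{b0}
\big\|b^0-U(1-\bar w^{-2})+(\dot r/r)w\big\|_{C^{1,1/20}(\bar E)}\le CU^3,\qquad|\dot r|\le Cd.
\end{equation}

\section{A Confinement Lemma Regarding the Vorticity}\label{sec:conf}
We have $|\varpi|\le C\eps$ and $|\supp\varpi|\lesssim1$, so $|V|\lesssim\eps$. By \eqref{b0} and Gronwall's inequality, $|w|\lesssim\tau$ on $\supp\varpi$. If $D_*$ is small, it follows that $|\dot rw|\le U^3$ and $|b|\lesssim1$ there.

\subsection{The Velocity Near the Rear Point}
The variable $\zeta=(w-1)/(w+1)$ maps the upper half of $E$ onto the first quadrant $Q_1$. The free surface becomes $\{\zeta_1=0\}$, and its rear point becomes $\zeta=0$. Let $\beta=b\,d\zeta/dw$ be the particle velocity in this variable, and let $\hat J=|dz/d\zeta|^2$. The next lemma is a version of \cite[Lemma 3.1]{KS}.

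\begin{lem}\label{lem:BS}
There are $\lambda_1(t),\lambda_2(t)\in[U,3U]$ such that for $|\zeta|\le1/4$,
\[
\big|\beta-(\lambda_1\zeta_1,-\lambda_2\zeta_2)-\Lambda(t,|\zeta|)\bar\zeta\big|\le CU|\zeta|^{21/20}+O(\eps|\zeta|),
\]
where
\[
\Lambda(t,x)=\frac4{\pi\hat J(t,0)}\int_{Q_1\cap\{x<|y|<1/2\}}\frac{y_1y_2}{|y|^4}\,\hat J\omega\,dy\ge0.
\]
The contribution of $V/J$ to $\beta$ is $\Lambda(t,|\zeta|)\bar\zeta+O(\eps|\zeta|)$.
\end{lem}
\begin{proof}
The contribution of $b^0$ is tangent to both axes, so its differential at $0$ is diagonal. By \eqref{b0}, the entries are within $CU^3$ of $2U$ and $-2U$, and the Taylor remainder is at most $CU|\zeta|^{21/20}$.

The contribution of $V/J$ is $\hat J^{-1}\nabla_\zeta^\perp\psi$. Extend $\hat J\omega$ to the plane as an odd function of each variable. The complex conjugate of $\nabla^\perp_\zeta\psi$ is then
\[
\frac1{2\pi i}\int_{\R^2}\frac{\zeta}{\zeta^2-y^2}\,\hat J\omega\,dy.
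\]
The regions $|y|\le2|\zeta|$ and $|y|\ge1/2$ contribute $O(\eps|\zeta|)$, by the $L^\infty$ and $L^1$ bounds respectively. In between we may replace the kernel by $-\zeta/y^2$, with the same error, and only $\Im y^{-2}$ survives by oddness. Finally, $\hat J$ is Lipschitz near $0$ and $|\zeta|\Lambda(t,|\zeta|)\le C\eps$, so $\hat J^{-1}$ may be frozen at $0$.
\end{proof}

\subsection{The Vorticity Leaves the Bubble}
\begin{lem}\label{lem:conf}
With $c_0=U/100$, we have
\[
\big|\supp\varpi(t)\cap\{|w|\le c_0t+4\}\big|\lesssim e^{-c_0t},\qquad\int|\varpi w_2|\lesssim\eps.
\]
\end{lem}
\begin{proof}
Follow a particle in $\supp\varpi$, and let $\Upsilon=\Re(w+1/w)-2$. Initially $\Re w\ge0$, that is, $\Upsilon\ge-2$. In this region $|\zeta|\le|1-w^{-2}|\le4|\zeta|$ and $\min(|\Upsilon|,1)\le6|\zeta|^2$.

We have $\dot\Upsilon=\Re((1-w^{-2})b)$. The field $b^0-U(1-\bar w^{-2})$ vanishes at $w=1$, so by \eqref{b0} it is bounded by $CU^3|\zeta|$ at the particle. Since $\Upsilon=\Re(4\zeta^2/(1-\zeta^2))$, the field $\Lambda\bar\zeta$ does not decrease $\Upsilon$ when $|\zeta|\le1/4$. For $|\zeta|\ge1/4$ we use $|V|\lesssim\eps$. For small $U$ and $\eps$ we conclude that
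\[
\dot\Upsilon\ge\frac U2|\zeta|^2\ge\frac U{12}\min(|\Upsilon|,1).
\]
In particular the condition $\Upsilon\ge-2$ persists.

Let $t$ be large and $|w(t)|\le c_0t+4$. Then $\Upsilon(t)<Ut/48$, which forces $\Upsilon(3t/4)<1$, and hence $\Upsilon(t/2)\le e^{-Ut/48}$. Also $\Upsilon(t/4)\ge-Ce^{-Ut/48}$. Thus $\int_{t/4}^{t/2}|\zeta|^2\,dt'\lesssim e^{-Ut/48}$. Every such particle therefore spends at least half of $[t/4,t/2]$ in one fixed set of area $O(e^{-Ut/48})$. The first claim follows from Fubini's theorem and incompressibility.

Let $N$ be the Newtonian potential of $\varpi$, extended by zero. Then $\psi(w)=N(w)-N(1/\bar w)$, and on $\supp\varpi$,
\begin{equation}\label{bfar}
b=r^{-2}\nabla^\perp N-\dot c/r-(\dot r/r)w+O(|w|^{-2}+d|w|^{-1}).
\end{equation}
By the sign condition, $I:=\int\varpi w_2=\int|\varpi w_2|$. By antisymmetry of the kernel, $\int\varpi\nabla^\perp N=0$. So $|\dot I|=|\int\varpi\Im b|\lesssim dI+\eps\tau^{-2}$, and $I\lesssim\eps$.
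\end{proof}

Set $\|f\|_\star=\||w|^{-3}f\|_{L^1(E)}+\|f\|_{L^{20}(A)}$.

\begin{lem}\label{lem:psi}
For $2<q<\infty$ we have $\|V\|_{W^{1,q}(E)}+\|V_t\|_{L^q(E)}\lesssim\eps$, and
\begin{gather}
\|V\|_{W^{1,q}(A)}+\|V_t\|_{L^q(A)}+\|w^{-3}\psi_{tt}\|_\star\lesssim\eps\tau^{-2},\label{V}\\
\|w^{-3}\psi_t\|_\star+\big\||VV_t|+|V_t|^2+|\psi_{tt}|(|\nabla V|+|V/w|)\big\|_\star\lesssim\eps\tau^{-5/2}.\label{Vt}
\end{gather}
\end{lem}
\begin{proof}
With $\dot b=b_t+b\cdot\nabla b$, the continuity equation gives, in $\R^2$,
\[
\Delta N_t=-\p_j(\varpi b_j),\qquad\Delta N_{tt}=\p_j\p_l(\varpi b_jb_l)-\p_j(\varpi\dot b_j),
\]
with summation over $j$ and $l$. The Calder\'on--Zygmund and Hardy--Littlewood--Sobolev inequalities yield
\begin{equation}\label{CZ}
\|\nabla N\|_{L^q\cap L^\infty}+\|\nabla^2N\|_{L^q}+\|N_t\|_{L^\infty}+\|\nabla N_t\|_{L^2\cap L^q}+\|N_{tt}\|_{L^q}\lesssim\eps.
\end{equation}
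For the last term we used $\|\dot b\|_{L^2(\supp\varpi)}\lesssim1$, which follows from the other terms and \eqref{incr}.

At a fixed time, split each source at $|w|=c_0t+4$ into a near part and a far part. By Lemma \ref{lem:conf}, the near potentials satisfy \eqref{CZ} with an extra exponentially decaying factor. The far potentials $N^f,N^f_t,N^f_{tt}$ are odd in $w_2$. In the disk $\mathcal B=\{2|w|\le c_0t+4\}$, their kernels and the moment bound give
\[
|\nabla N^f(0)|+|\nabla^2N^f|+|\nabla N^f_{tt}|\lesssim\eps\tau^{-2},\qquad|\nabla^2N_t^f|\lesssim\eps\tau^{-3}.
\]
Furthermore,
\[
2\pi|\nabla N^f_t(0)|=\Big|\Im\int\varpi^fb\,w^{-2}\Big|\lesssim\eps\tau^{-3}.
\]
To see this, insert \eqref{bfar}. The terms with $\dot c$ and $\dot r$ are controlled by the moment bound, because $|\Im w^{-j}|\le j|w_2||w|^{-j-1}$. For $\nabla^\perp N^f$, symmetrize the double integral and use $|w^{-2}-y^{-2}|\lesssim\tau^{-3}|w-y|$ on $\supp\varpi^f$. The remaining terms are smaller.

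Thus in $\mathcal B\cap E$, up to exponentially small near contributions,
\[
|V/w|+|\nabla V|+|\psi_{tt}/w|\lesssim\eps\tau^{-2},\qquad|V_t/w|+|\psi_t/w^2|\lesssim\eps\tau^{-3}.
\]
These bounds give the claimed estimates in $\mathcal B$, which contains $A$. Outside $\mathcal B$, use \eqref{CZ} with $q=8/3$, together with $\||w|^{-3}\|_{L^4(\mathcal B^c)}\lesssim\tau^{-5/2}$.
\end{proof}

\section{An Expansion of the Vortical Pressure}\label{sec:press}
Let $\sA$ and $\sB$ be the derivatives of \eqref{P1} in $z$ and in $\Theta$, with $\varpi$ fixed, at time $t$. Thus $\sA\xi$ is given by \eqref{P1} with $1/J$ replaced by $-2J^{-1}\Re(\xi'/z')$, and
\[
\langle\sB\vartheta_1,\vartheta\rangle=\int\frac\varpi J\Im(\bar G_{\vartheta_1}G_\vartheta)+\oint\frac gJ\Im(\bar G_{\vartheta_1}G_\vartheta).
\]
Note that $\sB$ is antisymmetric.

\begin{prop}\label{prop:P}
Let $\theta=99/100$. Then
\begin{equation}\label{holder}
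\|P\|_{C^\theta}+\|g\|_{C^\theta}+s^{-\theta}\|\Delta_sg\|_{L^\infty}\lesssim\eps\tau^{-2}.
\end{equation}
Moreover, there is $P_1(t)$ with $\|P_1\|_{-1/10}\lesssim\eps\tau^{-5/2}$ such that
\begin{equation}\label{exp}
\big\|\Delta_s(\chi P)-sP_1-\chi\sA\Delta_sz-\chi\sB\Delta_s\Theta\big\|_{-1/10}\lesssim\eps s^{9/5}\tau^{-21/10}.
\end{equation}
\end{prop}
\begin{proof}
The bounds on $g$ follow from \eqref{V}, with $q$ large, and Morrey's inequality in $(t,w)$. In the same way $\|\Delta_sV\|_{L^\infty(E)}\lesssim\eps s^\theta$. By \eqref{P1}, $P$ consists of two kinds of terms. The first is the mean-free part of a Cauchy transform of $\varpi(\bar G+V)/J$, to which we apply Lemma \ref{lem:conf}. The second consists of products of $g$ or $g^2$ with Lipschitz functions, and of their Hilbert transforms. This proves \eqref{holder}.

For bounded holomorphic functions in $E$ we have
\begin{equation}\label{ext}
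\begin{gathered}
\|f\|_{L^2(A)}\le C\|f\|_{-1/2},\qquad\|f\|_{L^4(A)}\le C\|f\|_0,\\
\|f'\|_{L^{20/19}(A)}\le C\|f\|_{1/10},\qquad\|f_1'f_2\|_{L^{50/49}(A)}\le C\|f_1\|_{1/20}\|f_2\|_{1/20}.
\end{gathered}
\end{equation}
The first line is standard. The second follows from $\|f'\|_{L^2(|w|=1+x)}\le Cx^{\rho-1}\|f\|_\rho$ and from $H^{1/20}\subset L^{20/9}$ on circles.

We prove \eqref{exp} for $\chi=1$ in three steps, testing against $\vartheta$ with $\|\vartheta\|_{1/10}\le1$.

\emph{Step 1.} Freeze $z$ and $G$ at time $t$, and let $f(s)$ be \eqref{P1} evaluated with $\varpi(t+s)$. The equality of \eqref{P1} and \eqref{P2} holds for any $z,G,\varpi$, so we may differentiate \eqref{P2}. The term containing $V_{tt}$ is integrated by parts, using that $F_\vartheta'$ is holomorphic and that $\psi_{tt}=0$ on the circle:
\[
\int V_{tt}\frac{VF'_\vartheta}{\bar z'}=-2i\int\psi_{tt}F_\vartheta'\,\p_{\bar w}\Big(\frac V{\bar z'}\Big).
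\]
We have $|F'|+|z''|\lesssim|w|^{-3}$ in $E$. Also $F_\vartheta'$ is bounded in $L^{20/19}(A)$, and $|F_\vartheta'|\lesssim|w|^{-3}$ for $|w|\ge2$. Lemma \ref{lem:psi} therefore gives $|f'|\lesssim\eps\tau^{-5/2}$ and $|f''|\lesssim\eps\tau^{-2}$. Define $\langle P_1,\vartheta\rangle=f'(0)$. Then
\[
|f(s)-f(0)-sf'(0)|\lesssim\eps\min(s\tau^{-5/2},s^2\tau^{-2})\le\eps s^{9/5}\tau^{-21/10}.
\]

\emph{Step 2.} Keep $\varpi(t+s)$ fixed in \eqref{P1}, and move $z,G$ from time $t$ to time $t+s$. By \eqref{incr}, $\|\Delta_sz'\|_{11/20}+\|\Delta_sG\|_{1/20}\le Cds$. So the terms at least quadratic in these increments are $O(\eps\tau^{-2}d^2s^2)$. The linear terms are $\sA\Delta_sz+\sB\Delta_s\Theta$, except that they contain $\varpi,V,g$ at time $t+s$.

\emph{Step 3.} In these linear terms, replacing $g$ and $V$ by their values at time $t$ costs $O(\eps\tau^{-2}d\,s^{1+\theta})$. Replacing $\varpi$ produces $\int\Phi\,\Delta_s\varpi$, where $\Phi$ is the rest of the integrand. By \eqref{ext}, $\|\nabla\Phi\|_{L^{50/49}(A)}\lesssim ds$, and $|\nabla\Phi|\lesssim ds|w|^{-2}(1+|\nabla V|)$ for $|w|\ge2$. The continuity equation and Lemma \ref{lem:conf} give
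\[
\Big|\int\Phi\,\Delta_s\varpi\Big|\lesssim\int_t^{t+s}\!\!\int|\varpi(t')||\nabla\Phi|\,dt'\lesssim\eps\tau^{-2}d\,s^2.
\]
This proves \eqref{exp} for $\chi=1$. In general replace $P_1$ by $\chi P_1+\chi'P$, and use $|\chi'|\le C\tau^{-1}$ and $|\chi''|\le C\tau^{-2}$.
\end{proof}

By \eqref{ext} and Lemma \ref{lem:conf}, $\|\sA\xi\|_0\lesssim\eps\tau^{-2}\|\xi_\alpha\|_0$, and $\sB$ has norm $O(\eps\tau^{-2})$ on $L^2$ and on $H^{-1/2}$. Hence \eqref{exp} gives $\|\Delta_s(\chi P)\|_{-1/10}\lesssim\eps\tau^{-2}s$ and $\|(\chi P)_h\|_{-1}\lesssim\eps\tau^{-2}h^{7/5}$. Interpolating the first bound with \eqref{holder}, and summing the second in \eqref{LP}, we obtain
\begin{equation}\label{Pcor}
\|\Delta_s(\chi P)\|_0\lesssim\eps\tau^{-2}s^{9/10},\qquad[\chi P]_{1/2}+|(\chi P)_t|_{-1}\lesssim\eps.
\end{equation}

\section{Estimates of the Free Boundary}\label{sec:energy}
\subsection{Reduction to the Energy Norm}
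\begin{lem}\label{lem:rec}
If $U_0$ is small, then $D\le CD_0+O(\eps)$.
\end{lem}
\begin{proof}
We use that $H^1$ multiplies $H^\rho$ for $|\rho|\le1$. The functions $z_t$ and $\phi_\alpha$ are bounded by $CU$ in $C^{2/5}_tH^1$, and $z_\alpha-iw$ is bounded by $CU$ in $C_t^{2/5}H^{3/2}$.

Differentiating \eqref{PG} with $\delta=z_t$ gives $|z_{tt}|_{-1/2}\le CD_0$. Then $[z_t]_1\le CD_0$, and $\Theta=\Im(\bar z_tz_\alpha)$ gives $[\phi_\alpha]_1\le CD_0+CUD$.

Since $Q$ is quadratic in $(G,z_t)$,
\[
[Q]_{1/2}+|Q_t|_{-1}+\sup_t\|Q-Q_*\|_{3/4}\le CUD,
\]
where $Q_*$ is the value of $Q$ at $X_*$. Also $|\kappa_t|_{-1}\le CD_0$. So \eqref{gal} and \eqref{Pcor} give $|\phi_{tt}|_{-1}\le CD_0+CUD+O(\eps)$.

Finally, write $\Pi\kappa=\phi_t+\Pi(Q+\chi P)$. The map $z_\alpha\mapsto\kappa$ is smooth from $H^\rho$ to $H^{\rho-1}$ for $\rho=3/2$ and $\rho=7/4$. Its differential along \eqref{z} is within $CU$ of \eqref{L}. We invert \eqref{L} on the modes of order at least two, first for time increments and then for the difference from $X_*$. This gives
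\[
[z_\alpha]_{3/2}+\sup_t\|z_\alpha-z_{*\alpha}\|_{7/4}\le CD_0+C\sup_t\|\phi_{\alpha t}\|_{-1/4}+CUD+O(\eps).
\]
By \eqref{LP} and interpolation, $\|\phi_{\alpha t}\|_{-1/4}\le C(D_0+[\phi_\alpha]_1)$. Add these estimates and absorb $CUD$.
\end{proof}

\subsection{The Energy Estimate}
\begin{lem}\label{lem:en}
We have $D_0^2\le CUD^2+O(D^3+\eps D)$.
\end{lem}
\begin{proof}
Fix $h\le1$, and define $f_h$ as in \eqref{LP} with the kernel $k'$ or $k''$, which we again call $k$. Put
\[
\Xi=X_h=(\xi,\eta),\qquad Y=\Xi_t=(\delta,\eta_t).
\]
Call a term \emph{acceptable} if it is $O\big(h^{14/5}(d^3+\eps\tau^{-21/10}d)\big)$, and write $\simeq$ for equality up to such terms. We apply $(\cdot)_h$ to \eqref{weak}, holding the test function $Y=Y(t)$ fixed. Products are expanded by
\begin{equation}\label{prod}
(f_1f_2)_h=f_{1,h}f_2+f_1f_{2,h}+\int k(s)\,\Delta_{hs}f_1\,\Delta_{hs}f_2\,ds.
\end{equation}

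\emph{Step 1: the left side of \eqref{weak}.} Suppose that $X_j=(z_j,\phi_j)$ satisfy
\begin{equation}\label{tri}
\begin{gathered}
\|z_1\|_{11/20}\lesssim dh,\qquad\|\phi_1\|_{1/4}+\|z_2\|_{1/4}\lesssim dh^{9/10},\\
\|z_2\|_{1/2}+\|\phi_2\|_0\lesssim(d+\eps\tau^{-2})h^{11/15},\qquad\|z_3\|_0+\|\phi_3\|_{-1/2}\lesssim dh^{16/15}.
\end{gathered}
\end{equation}
Then $\oint\det(X_1,X_2,X_3)$ is acceptable. Indeed, it is bounded by a multiple of
\[
\|\phi_1\|_{1/4}\|z_2\|_{1/4}\|z_3\|_0+\|z_1\|_{11/20}\big(\|\phi_2\|_0\|z_3\|_0+\|z_2\|_{1/2}\|\phi_3\|_{-1/2}\big),
\]
and the powers of $h$ are $43/15$ and $14/5$. By \eqref{blocks} and \eqref{incr}, the bounds \eqref{tri} hold for $X_1\in\{\Delta_{hs}X_\alpha,\Xi_\alpha\}$, $X_2=\Delta_{hs}X_t$ and $X_3\in\{Y,\Xi/h\}$. Since $\det(X_\alpha,Y,Y)=0$, \eqref{prod} shows that the left side is $\simeq\oint\det(\Xi_\alpha,X_t,Y)$.

\emph{Step 2: the Hamiltonian.} Only the length needs attention. Its variation is $\oint\mathsf t(z_\alpha)\cdot\delta_\alpha$, where $\mathsf t(y)=y/|y|$. We have $\|\Delta_sz_\alpha\|_{L^\infty}\le Cds$ and $\|\Delta_sz_\alpha-sz_{\alpha t}\|_0\le ds^{7/5}$. By Taylor's formula,
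\[
\Delta_s\mathsf t(z_\alpha)=\mathsf t'(z_\alpha)\Delta_sz_\alpha+\tfrac12s^2\mathsf t''(z_\alpha)(z_{\alpha t},z_{\alpha t})+O_{L^2}(d^2s^{12/5}).
\]
The kernel annihilates $s^2$, and $\|\delta_\alpha\|_0\le Cdh^{2/5}$. So $(W'(X))_hY\simeq W''(X)(\Xi,Y)$.

\emph{Step 3: the vortical term.} Let $\vartheta_1=\Im(\bar z_t\xi_\alpha)$. By \eqref{prod}, $\Theta_h=\Theta_\delta+\vartheta_1+O_{L^2}(d^2h^2)$. We use \eqref{exp}, \eqref{prod}, the bound $\|\delta\|_{1/10}\le Cdh$, and the cancellation $\langle\sB\Theta_\delta,\Theta_\delta\rangle=0$. They give
\begin{equation}\label{vort}
\big(\chi\langle P,\Theta_\delta\rangle\big)_h\simeq\chi\oint P\Im(\bar\delta\xi_\alpha)+\chi\langle\sA\xi+\sB\vartheta_1,\Theta_\delta\rangle.
\end{equation}
By \eqref{blocks}, every term of size $O(\eps\tau^{-2}\|\xi\|_{1/2}\|\delta\|_0)$ is acceptable. The area integrals in $\sA$ and $\sB$ have this size, by Lemma \ref{lem:conf} and the first line of \eqref{ext}.

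For the boundary integrals, note that $\xi$ and $\delta$ have no frequencies above $1$. Hence, for $f\in C^\theta$, we have the Hankel bounds
\begin{gather*}
\|(1-\mathbb P_-)(f\delta)\|_{1/2}\le C\|f\|_{C^\theta}\|\delta\|_0,\qquad
\|(1-\mathbb P_-)(f\xi_\alpha)\|_0\le C\|f\|_{C^\theta}\|\xi\|_{1/2},\\
\Big|\oint f\xi_\alpha\delta\Big|\le C\|f\|_{C^\theta}\|\xi\|_{1/2}\|\delta\|_0.
\end{gather*}
Indeed, the dyadic block of $f$ at frequency $2^j$ has size $2^{-\theta j}$, all other frequencies involved are at most $C2^j$, and $\theta>1/2$. By the first two bounds we may replace $iwG_{\Theta_\delta}$ by $-\delta\bar z_\alpha$, and $iwG_{\vartheta_1}$ by $\bar z_t\xi_\alpha$. Thus
\[
\langle\sA\xi+\sB\vartheta_1,\Theta_\delta\rangle\simeq\oint\frac gJ\Big\{2\Re\frac{\xi_\alpha}{z_\alpha}\,\Im\Big(\big(\phi_\alpha-i\Theta+\tfrac g2\big)\delta\bar z_\alpha\Big)-\Im\big(z_t\bar z_\alpha\bar\xi_\alpha\delta\big)\Big\}.
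\]
Now use $2\Re x\Im y=\Im(xy)+\Im(\bar xy)$, and discard the term containing $\xi_\alpha\delta$ by the third bound. The coefficient of $\bar\xi_\alpha\delta$ that remains is $\phi_\alpha-i\Theta+g/2-z_t\bar z_\alpha$. It is real, because $\Im(z_t\bar z_\alpha)=-\Theta$. Therefore \eqref{vort} becomes
\[
\big(\chi\langle P,\Theta_\delta\rangle\big)_h\simeq\oint\nu\Im(\bar\delta\xi_\alpha),\qquad
\nu=\chi P-\frac{\chi g}J\Big(\phi_\alpha-\Re(\bar z_tz_\alpha)+\frac g2\Big).
\]
By \eqref{holder} and \eqref{Pcor}, $\|\nu\|_{C^\theta}+s^{-9/10}\|\Delta_s\nu\|_0\lesssim\eps\tau^{-2}$.

\emph{Step 4: the modified energy.} Let $M=X_t+(0,\nu)$ and $\tilde M=\int m(s)M(t+hs)\,ds$. Both $M-\tilde M$ and $h\tilde M_t$ satisfy the bounds required of $X_2$ in \eqref{tri}. So Steps 1--3 give
\[
W''(X)(\Xi,Y)-\oint\det(\Xi_\alpha,\tilde M,Y)\simeq0.
\]
Integration by parts in $\alpha$ shows that
\[
\frac d{dt}\oint\det(\Xi_\alpha,\tilde M,\Xi)=2\oint\det(\Xi_\alpha,\tilde M,Y)+\oint\det(\Xi_\alpha,\tilde M_t,\Xi)+\oint\det(\Xi,\tilde M_\alpha,Y).
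\]
The second term is acceptable by \eqref{tri}. For the third, use $\|z_{\alpha t}\|_{L^\infty}+\|\phi_{\alpha t}\|_0\le Cd$. Use also that a product of two $H^{1/4}$ functions lies in $W^{1/5,1}$, so that it can be paired with $\nu_\alpha$. The third term is then bounded by a multiple of
\[
d\big(\|\xi\|_0\|\eta_t\|_0+\|\eta\|_0\|\delta\|_0\big)+(d+\eps\tau^{-2})\|\xi\|_{1/4}\|\delta\|_{1/4},
\]
which is acceptable by \eqref{blocks}. Differentiating the coefficients of $W''(X)$ costs $Cd\|\xi\|_1^2$, which is acceptable as well. Hence
\[
\mathcal E=W''(X)(\Xi,\Xi)-\oint\det(\Xi_\alpha,\tilde M,\Xi)
\]
has an acceptable time derivative. It vanishes for $t\ge T$, so
\begin{equation}\label{E}
|\mathcal E(t)|\lesssim h^{14/5}\tau^{-11/5}(D^3+\eps D).
\end{equation}

\emph{Step 5: coercivity.} Replace $z$ by $w$ and $\tilde M$ by $(0,1)$ in $\mathcal E$. By \eqref{zt} and \eqref{blocks}, this changes $\mathcal E$ by at most $CUd^2h^{14/5}$, provided $\eps$ is small. The resulting form is
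\[
\langle|\p_\alpha|\eta,\eta\rangle+\pi\sum_jj(j+2)a_{j,h}^2-2\pi r_h^2.
\]
Applying \eqref{prod} to the area relation in \eqref{z} gives $|r_h|\le CUdh^{7/5}$. Together with \eqref{E}, this yields
\begin{equation}\label{final}
\|z_{\alpha,h}\|_0^2+\|\phi_{\alpha,h}\|_{-1/2}^2\le h^{14/5}\tau^{-11/5}\big(CUD^2+O(D^3+\eps D)\big).
\end{equation}

\emph{Step 6: low time frequencies.} We also need \eqref{final} for $h=1$ and the kernels $m'$ and $m''$, of which we use only that they have integral zero. Keep $Y=\p_tX_h$, but now let $\Xi$ be $X_h$ minus its mean in $\alpha$. Both are bounded by $Cd$ in $H^{5/2}\times H^2$, and $\Xi=0$ for $t\ge T$. Steps 1--5 apply, with three additional terms. The term with $s^2$ in Step 2 contributes $O(d^3)$. The term $sP_1$ in \eqref{exp} contributes $O(\eps\tau^{-5/2}d)$. The function $Y-\Xi_t$, which is constant in $\alpha$, contributes
\[
\oint\det(\Xi_\alpha,\tilde M,Y-\Xi_t)=-\oint\det(\Xi,\tilde M_\alpha,Y-\Xi_t)=O\big((d+\eps\tau^{-2})d^2\big).
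\]
All three are acceptable.

Thus \eqref{final} controls the first two time derivatives of every term in the decomposition \eqref{LP} of $X_\alpha$. Summing over $h$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Lemmas \ref{lem:rec} and \ref{lem:en} give $D^2\le CUD^2+O(D^3+\eps D+\eps^2)$. Choose first $U_0$ and then $D_*$ so small that the terms $CUD^2$ and $O(D^3)$ can be absorbed.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}
\begin{proof}[Proof of Theorem \ref{main}(a)]
Decrease $\eps_0$ so that Proposition \ref{key} gives $D\le D_*/2$. We first solve the approximate problem for fixed $n$ and $T$.

Let $y\in\R^{2n+1}$ consist of $a_1,\dots,a_n$ and the nonconstant coefficients of $\phi$. Let $\mathcal O$ be the bounded open set of paths $y\in C([0,T])$ with $\|z'-1\|_{L^\infty}<1/10$ and $\|\phi_\alpha\|_{L^\infty}<1$. For such a path $z$ is conformal. Replace $z_t$ in $b$ and $Q$ by the expression \eqref{PG} with $\Theta_\delta=-|\p_\alpha|\phi$. Then \eqref{transport} is the 2D Euler vorticity equation in $E$, modified by a given weight and a given tangent drift, both smooth in $w$. The classical argument based on the log-Lipschitz estimate (see \cite{MP}) gives a unique solution on $[0,T]$ with the initial value in \eqref{data}. It is smooth in $w$, compactly supported, and depends continuously on $y$.

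So \eqref{gal} and \eqref{data} take the form
\[
y(t)=y_*-\int_t^T\big(\mathcal F(y(t'))+\mu\,\mathcal P[y](t')\big)\,dt',
\]
where $\mathcal F$ is a smooth vector field with $\mathcal F(y_*)=0$, and the right side is a compact map of $(\mu,y)$. For a solution, $c$ and the mean of $\phi$ are recovered by integration. The coefficient of $w$ in \eqref{PG} equals $\dot r$, because $\oint\Theta=0$.

By bootstrapping in the equations, solutions are smooth in time, with bounds that are locally uniform in $(\mu,y)$. Hence $D$ is continuous on the set of solutions. The subset $\Sigma$ on which $D\le D_*$ is compact in $[0,1]\times\mathcal O$. By Proposition \ref{key} it is also open in the set of solutions. So $\Sigma$ has a neighborhood whose closure contains no other solution, and the Leray--Schauder degree on the slices of this neighborhood is independent of $\mu$. For $\mu=0$ we have an ODE with the unique solution $y_*$, whose linearization is an invertible Volterra operator. The degree is therefore nonzero. Consequently there is a solution with $\mu=1$ and $D\lesssim\eps$.

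The standard logarithmic estimate for $\nabla^2\psi$, together with \eqref{b0}, gives
\[
\|\nabla b\|_{L^\infty}\lesssim1+\eps\log(2+\|\nabla\omega\|_{L^\infty}/\eps).
\]
Gronwall's inequality then yields the upper bound in \eqref{growth}, uniformly in $n$ and $T$.

Now let $n=T\to\infty$. Along a subsequence $X_*$ converges to a traveling bubble, and $z$, $z_t$, $z_\alpha$, $z_{\alpha\alpha}$, $\phi_\alpha$, $\phi_t$, $\omega$ and $P$ converge locally uniformly. The limit satisfies $D\lesssim\eps$, \eqref{transport}, and
\begin{equation}\label{limit}
\phi_t+Q+P=\kappa.
\end{equation}
Normalize the approximate pressures by \eqref{bern}. By \eqref{incr} and \eqref{CZ}, their gradients $-(\p_tu+u\cdot\nabla u)$ are bounded in $L^2(\calD_t)$, locally uniformly in time. So the limit solves \eqref{euler}, and by \eqref{limit} its pressure has trace $-\kappa=\mathcal H$.

Since $\omega$ is Lipschitz, $u$ and $b$ are $C^{1,1/20}$ up to the boundary, and hence so is $\omega$. The equation $\Delta p=-\operatorname{tr}(\nabla u)^2$ now shows that the solution is classical. Its energy is finite because $G,V\in L^2(E)$. The bounds in (a) follow from $D\lesssim\eps$, and from integrating \eqref{incr} in time.

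Finally, since $\varpi$ is Lipschitz, \eqref{P1} gives $P\in H^{21/20}$. By \eqref{limit} and \eqref{zt}, $\kappa\in H^{21/20}$, so $\Gamma_t\in H^{61/20}$. From $\Theta\in H^{31/20}$ and $\omega\in C^{1,1/20}$ we get $u\in H^s$ for $s<41/20$. This is the regularity stated in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
It remains to prove the lower bound, for which we adapt the barrier argument of \cite{KS}. The proof of Lemma \ref{lem:BS} applies to the limit solution. If $0\le\zeta_1\le\zeta_2\le1/20$, then $|\Lambda(t,|\zeta|)-\Lambda(t,\zeta_2)|\le C\eps$, and so
\begin{equation}\label{sector}
\Big|\frac{\beta_2}{\zeta_2}+\lambda_2+\Lambda(t,\zeta_2)\Big|<e(\zeta_2),\qquad e(x):=C_1Ux^{1/20}+C_2\eps.
\end{equation}
Here $C_1$ is universal and $C_2=C_2(U,R)$. Fix a small universal $c_1\le1/20$ and decrease $\eps_0$. Then $e(c_1)\le U/2$, and $\beta_1>0>\beta_2$ whenever $0<\zeta_1=\zeta_2\le c_1$.

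Define $x_\pm$ by
\[
\dot x_\pm=-x_\pm\big(\lambda_2+\Lambda(t,x_\pm)\pm e(x_\pm)\big),\qquad x_+(0)=c_1,\quad x_-(0)=\ell_0.
\]
As long as $x_-<x_+$, let
\[
\mathcal T_t=\{x_-(t)\le\zeta_2\le x_+(t),\ 0\le\zeta_1\le\zeta_2\}.
\]
Since $dz/d\zeta$ is close to $2$ near $\zeta=0$, the image of $\mathcal T_0$ lies in $\{|x|\le1/4,\ x_2\ge\ell_0\}$. So $\omega(0)=\eps$ on $\mathcal T_0$. By \eqref{sector}, particles cross the top and the bottom of $\mathcal T_t$ only outward. The same is true of the diagonal side, and the line $\zeta_1=0$ is invariant. Hence $\omega(t)=\eps$ on $\mathcal T_t$.

Let $L=\log(x_+/x_-)$. We have $\omega\ge0$ in $Q_1$, and $\mathcal T_t$ contains the set $\{\sqrt2x_-<|\zeta|<x_+,\ 0<\zeta_1<\zeta_2\}$. So for a universal $c_*>0$,
\[
\dot L=\Lambda(t,x_-)-\Lambda(t,x_+)-e(x_-)-e(x_+)\ge c_*\eps(L-1)-2C_2\eps-2C_1Ux_+^{1/20}.
\]
Since $x_+\le e^{-Ut}$, the time integral of $2C_1Ux_+^{1/20}$ is at most $40C_1$. It follows that
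\[
L(t)\ge(L(0)-C_3)e^{c_*\eps t},\qquad C_3=1+2C_2/c_*+40C_1.
\]
Choose $\ell_0=c_1e^{-C_3-1}$. Then $L(t)\ge e^{c_*\eps t}$. In particular $x_-<x_+$ for all time, and $x_-(t)\le c_1\exp(-e^{c_*\eps t})$.

The points $\zeta=ix_-(t)$ and $\zeta=0$ lie on the free surface, and they are joined by an arc of $\Gamma_t$ of length at most $3x_-(t)$. The vorticity equals $\eps$ at the first point and vanishes at the second. By the mean value theorem,
\[
\|\nabla\omega(t)\|_{L^\infty(\Gamma_t)}\ge\frac{\eps}{3x_-(t)}\ge\eps\exp\big(e^{c_*\eps t}\big).\qedhere
\]
\end{proof}

\end{document}
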